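\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\def\zz{\mathbb{Z}}
\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\im{\mathrm{Im}\,}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title{Symplectic billiards in algebraic ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Birkhoff conjecture for symplectic billiards for all algebraic
tables: if a neighbourhood of the boundary of the phase space is filled by
invariant curves, then the table is an ellipse. The table may have any degree
and any complex singularities, and it need not be symmetric or close to an
ellipse. The same conclusion holds if the billiard has a non-constant
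meromorphic first integral near a single boundary point.
\end{abstract}

\maketitle

\thispagestyle{empty}

A guiding problem in the theory of convex billiards is the conjecture, named
after Birkhoff, that only ellipses are integrable near the boundary. The
question makes sense for other reflection laws too. In the symplectic billiard
of Albers and Tabachnikov \cite{at}, the perimeter of an inscribed polygon is
replaced by its area, and again ellipses are expected to be the only integrable
tables. Baracco and Bernardi \cite{bb} proved this when the entire phase space
is foliated by invariant curves. With Nardi \cite{bbn} they treated centrally
symmetric tables for which the foliation reaches an invariant curve of
$4$-periodic points. Tsodikovich \cite{ts} proved it for rationally integrable
tables close to an ellipse. For ordinary and outer billiards there is also an
algebraic theory, which classifies the tables with a polynomial first integral.
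It is due to Bolotin, Bialy, Mironov and Glutsyuk in the first case \cite{bo}
\cite{bm} \cite{gl}, and to Tabachnikov, Glutsyuk and Shustin in the second
\cite{ta} \cite{gs}.

The three results on symplectic billiards all use invariant curves far from the
boundary. Here we assume invariant curves only in an arbitrarily thin collar,
and we prove the conjecture for every algebraic table. The invariant curves are
only required to be continuous. We first show that their existence makes the
formal vector field interpolating the billiard map converge. The coefficients
of this vector field are polynomials in the affine curvature and its
derivatives, so for an algebraic table they are meromorphic functions on a
compact Riemann surface. Unless the table is a conic, the affine curvature has
a pole on this surface, and we show that any pole forces divergence. The
conjecture for tables that are not algebraic is not settled here.

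\section{Definition and main theorem} \label{mainthm}

We write $[u,v]$ for the determinant of two plane vectors. By an \emph{oval} we
mean a real analytic simple closed curve $\gamma$ in $\rr^2$ with positive
curvature. We parametrise it by affine arc length $s$, so that
\begin{equation} \label{affine}
[\gamma',\gamma'']=1 \quad , \quad \gamma'''=-k\gamma' \, .
\end{equation}
The function $k$ is the affine curvature. It is constant exactly for conics.
After a dilation we may assume that $s$ runs through $\rr/\zz$. The oval is
\emph{algebraic} if some non-zero polynomial vanishes on it.

The phase space of the symplectic billiard consists of the pairs $(s_0,s_1)$
with $s_0<s_1<s_0^*$, modulo simultaneous integer translation. Here $s_0^*$ is
the first parameter after $s_0$ where the tangent is parallel to
$\gamma'(s_0)$. The billiard map $T$ sends $(s_0,s_1)$ to the pair $(s_1,s_2)$
in the phase space with
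\begin{equation} \label{law}
[\gamma'(s_1),\gamma(s_2)-\gamma(s_0)]=0 \, .
\end{equation}
We use the coordinates $s=s_0$ and $y=s_1-s_0$, and we call the circle $y=0$
the \emph{boundary}. As we recall in Section \ref{properties}, the map $T$
extends holomorphically to a complex neighbourhood of the boundary, which it
fixes pointwise. A \emph{first integral} is a non-constant function $J$ with
$J\circ T=J$.

\begin{definition}
The symplectic billiard is \emph{integrable near the boundary} if there is a
$y_0>0$ such that each point $(s,y)$ with $0<y<y_0$ lies on a $T$-invariant
graph of a continuous function on $\rr/\zz$.
\end{definition}

By Birkhoff's theorem, non-contractible invariant circles of an area preserving
twist map are graphs. So the condition holds whenever a collar of the boundary
is foliated by such circles.

\begin{example} \label{ellipse}
If $\gamma$ is a circle, equation (\ref{law}) says that $s_2-s_1=s_1-s_0$.
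The construction is affinely invariant, so for every ellipse we have
$T(s,y)=(s+y,y)$. The function $y$ is a first integral and its level sets are
invariant graphs.
\end{example}

We will show that there are no other algebraic examples.

\begin{thm} \label{main}
For the symplectic billiard in an algebraic oval $\gamma$, the following are
equivalent:
\begin{enumerate}
\item[(i)] it is integrable near the boundary;
\item[(ii)] it has a meromorphic first integral in a neighbourhood of some
point of the boundary;
\item[(iii)] $\gamma$ is an ellipse.
\end{enumerate}
\end{thm}

Condition (ii) covers, in particular, first integrals that are polynomial or
rational in the two endpoints of the chord. Nothing is assumed about the
singularities of the complex curve containing $\gamma$, or about its behaviour
at infinity.

\begin{example}
An oval whose support function is a trigonometric polynomial has a rational
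parametrisation, and so is algebraic. Such ovals are $C^\infty$-dense among all
ovals. The square of the support function of a centred ellipse has degree at
most $2$, so the only ellipses of this kind are circles. Hence no oval whose
support function is a trigonometric polynomial of degree at least $2$ is
integrable near the boundary.
\end{example}

Example \ref{ellipse} shows that (iii) implies (i). We prove that (i) implies
(ii) in Section \ref{integrals}, and that (ii) implies (iii) in Section
\ref{proof}.

\section{Properties} \label{properties}

This section is local, and applies to any analytic arc satisfying
(\ref{affine}). We give the derivative $k^{(j)}$ weight $j+2$ and the variable
$y$ weight $-1$. A power series in $y$ is called \emph{universal} if its
coefficients are polynomials in $k(s),k'(s),\ldots$ that do not depend on the
arc.

\begin{prop} \label{expansion}
The map $T$ extends holomorphically to a neighbourhood of $y=0$. It has the
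form $T(s,y)=(s+y,y_+)$, where $y_+=y+O(y^4)$ is universal and homogeneous of
weight $-1$. If $(s_j)$ is an orbit of the extended map, so is $(s_{-j})$. For
the $1$-form $\alpha=[\gamma'(s),\gamma(s+y)]\,ds$ we have
\begin{equation} \label{exact}
T^*\alpha-\alpha=-d\,[\gamma(s),\gamma(s+y)] \quad , \quad
d\alpha=w\,dy\wedge ds \quad , \quad w=y+O(y^3) \, .
\end{equation}
\end{prop}

\begin{proof}
Put $F(s,y)=[\gamma'(s),\gamma(s+y)-\gamma(s)]$. By (\ref{affine}) we have
\begin{equation} \label{ode}
F_{yyy}=-k(s+y)F_y \quad , \quad F=\tfrac12y^2-\tfrac1{24}k(s)y^4+O(y^5) \, .
\end{equation}
Thus $F$ is universal of weight $-2$. We can write $F=E^2/2$ with
$E=y-ky^3/24+O(y^4)$ holomorphic. Equation (\ref{law}) says that
$F(s+y,y_+)=F(s+y,-y)$, and its non-trivial solution is given by
\[ E(s+y,y_+)=-E(s+y,-y) \, . \]
The implicit function theorem gives the statements on $y_+$. The last equation
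is symmetric in $s_0$ and $s_2$, so orbits can be reversed. The first formula
in (\ref{exact}) is a restatement of (\ref{law}), and
$w=[\gamma'(s),\gamma'(s+y)]=F_y$.
\end{proof}

On power series in $y$ with coefficients analytic in $s$, the operator $T^*-1$
raises the order in $y$. We can therefore form
\begin{equation} \label{log}
X=\log T^*=\sum_{n\geq1}\frac{(-1)^{n-1}}{n}(T^*-1)^n \, .
\end{equation}
This is a derivation. It is the unique formal vector field with $Xs=O(y)$ and
$Xy=O(y^2)$ whose time-one map is $T$. It plays the role of the interpolating
Hamiltonian field of Marvizi and Melrose \cite{mm}. We have $(T^*-1)s=y$, and
$T^*$ preserves the universal series of a given weight. Hence
\begin{equation} \label{PQ}
Xs=y\sum_{n\geq0}P_ny^n \quad , \quad Xy=y\sum_{n\geq3}Q_ny^n \, ,
\end{equation}
where $P_0=1$, and $P_n,Q_n$ are universal polynomials of weight $n$ in $k$ and
its derivatives. We will need the linear part of $Q_n$.

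\begin{prop} \label{linear}
Let $q_n$ be the coefficient of the monomial $k^{(n-2)}$ in $Q_n$. Then
\[ \sum_{n\geq3}q_nz^{n-2}=\frac{ze^z}{e^z-1}\,G(z) \quad , \quad
G(z)=\int_0^1t(1-t)^2\sinh(tz)\,dt \, . \]
This series has a finite radius of convergence.
\end{prop}

\begin{proof}
We compute modulo terms of degree at least $2$ in $k$ and its derivatives, and
we write $D=d/ds$. From (\ref{ode}) we get
\[ F(s,y)\equiv\frac12y^2-\frac12\int_0^y(y-t)^2\,t\,k(s+t)\,dt \, . \]
With $s_1=s+y$, the equation $F(s_1,y_+)=F(s_1,-y)$ becomes
\[ y(y_+-y)\equiv\frac12\int_0^y(y-t)^2\,t\,\bigl(k(s_1+t)-k(s_1-t)\bigr)\,dt
=y^4\,G(yD)\,e^{yD}k \, . \]
On series that are linear in $k$ we have $T^*\equiv e^{yD}$. Substituting in
(\ref{log}) gives the formula. Finally
\[ G(2\pi i)=i\int_0^{1/2}t(1-t)(1-2t)\sin(2\pi t)\,dt\neq0 \, , \]
so the function we have found has a pole at $2\pi i$.
\end{proof}

\begin{prop} \label{converges}
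If $T$ has a meromorphic first integral near a boundary point, then $X$
converges near some boundary point.
\end{prop}

\begin{proof}
After moving the point along the boundary, and replacing the integral $J$ by
$1/J$ if necessary, we may assume that $J=\sum J_n(s)y^n$ is holomorphic. The
terms of order $y$ in $J\circ T=J$ show that $J_0$ is constant. We subtract it,
and let $J_N$ be the first non-zero coefficient. The terms of order $y^{N+1}$
show that $J_N$ is constant too. So $j=(J/J_N)^{1/N}=y+O(y^2)$ is a holomorphic
first integral.

In the coordinates $(s,j)$ we have $d\alpha=j\,\widetilde w\,dj\wedge ds$ with
$\widetilde w(s,0)=1$. Let $\theta$ be a primitive of $\widetilde w$ with
respect to $s$. Then $(\theta,j)$ are coordinates and
$d\alpha=j\,dj\wedge d\theta$. As $T$ preserves $j$ and $d\alpha$, it has the
form $(\theta,j)\mapsto(\theta+\beta(j),j)$ with $\beta(0)=0$. This is the
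time-one map of $\beta(j)\,\partial/\partial\theta$, which equals $X$ by
uniqueness.
\end{proof}

\section{First integrals} \label{integrals}

In this section the oval need not be algebraic. We call a real orbit segment
$(s_j)$ \emph{well ordered} if, for all integers $p$ and $q$, the sign of
$s_{j+q}-s_j-p$ does not depend on $j$. On an invariant graph $T$ acts through
an increasing homeomorphism of $\rr$ commuting with integer translations, so
all orbits on the graph are well ordered. The property is unchanged when an
orbit is reversed, and it is trivial on the boundary. Thus, if the billiard is
integrable near the boundary, all real orbit segments with $|y|$ small are well
ordered.

\begin{thm} \label{analytic}
Let $\gamma$ be an oval for which all real orbit segments sufficiently close to
the boundary are well ordered. Then $T$ has a holomorphic first integral in a
neighbourhood of the boundary.
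\end{thm}

We will conjugate $T$ to the shear $S(x,y)=(x+y,y)$ by the Newton iteration of
Moser \cite{mo}. As in R\"ussmann's work on normal forms \cite{ru}, an
integrability assumption disposes of the obstructions. The variable $y$ ranges
over a full complex disc, resonances included. All coordinate changes below are
real at real points.

We begin with a standard finite order normal form (cf. \cite{mrt}). For each
$N\geq3$ there are analytic coordinates $(x,y)$ near the boundary, differing
from the original ones by $O(y^2)$, in which
\begin{equation} \label{normalform}
T(x,y)=\bigl(x+y+a(x)y^N+O(y^{N+1}),\ y+b(x)y^{N+1}+O(y^{N+2})\bigr) \, .
\end{equation}
For $N=3$ this is Proposition \ref{expansion}. Suppose it holds for $N$. By
(\ref{exact}), the form $\alpha$ has the same integral over a circle
$y=\mathrm{const}$ and over its image. This gives $\int_0^1b\,dx=0$. So there
are periodic functions $u,v$ with $v'=b$ and $u'=a+v$. Conjugating by
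$(x+uy^{N-1},y+vy^N)$ we obtain (\ref{normalform}) for $N+1$.

For $\rho>0$ we put
\[ V_\rho=\{(x,y)\in\cc/\zz\times\cc \, : \, |\im x|<2\rho,\ |y|<\rho\} \quad ,
\quad W_\rho=V_\rho\cap S^{-1}V_\rho \, . \]
Let $r>0$ be small. We call coordinates on $V_\rho$, where $r\leq\rho\leq2r$,
\emph{admissible} if they satisfy two conditions. First, the map to the original
coordinates is within $r$ of the identity, and its differential is within
$1/10$ of the identity. Second, $d\alpha=w\,dy\wedge dx$ with $|w-y|\leq r/2$.

Given $0<\delta<r$, we write $a\lesssim b$ if $|a|\leq\delta^{-C}b$ for an
absolute constant $C$.

\begin{lem} \label{step}
There is an absolute constant $C_0$ with the following property. Let
$r\leq\rho-7\delta<\rho\leq2r$. Suppose that in admissible coordinates
$T=S+(f,g)$, with $|f|,|g|\leq\varepsilon\leq\delta^{C_0}$ on $W_\rho$. Then
there is a holomorphic map $\Phi=\mathrm{id}+(u,v)$ on $V_{\rho-3\delta}$ with
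$u,v\lesssim\varepsilon$, such that both components of $\Phi^{-1}T\Phi-S$ are
bounded by $\varepsilon^{3/2}$ on $W_{\rho-7\delta}$.
\end{lem}

\begin{proof}
Put $M=\lfloor\varepsilon^{-1/20}\rfloor$. We expand
$f=\sum f_l(y)e^{2\pi ilx}$, and likewise $g$, and we write
\[ \lambda_l(y)=e^{2\pi ily} \quad , \quad m_l=\max(1,|\lambda_l|) \quad , \quad
\mu_l=e^{-4\pi|l|(\rho-\delta)} \, . \]
Shifting the contour of integration inside $W_\rho$ gives
$|f_l|,|g_l|\leq\varepsilon\mu_lm_l$. Cauchy estimates will be used without
further mention.

\emph{Resonances.} Let $\omega=p/q$ with $1\leq q\leq M$ and
$|\omega|<\rho-\delta$. Suppose that $|\im x|<2(\rho-\delta)$ and
$|y-\omega|\leq2M\varepsilon$. For $-1\leq j\leq q+1$, the points
$z_j=(x_j,y_j)=T^j(x,y)$ are defined and satisfy
\begin{equation} \label{shadow}
z_j-(x+j\omega,\omega)\lesssim M^2\varepsilon \, .
\end{equation}
We have
\[ x_q-x-p=q(y-\omega)+\sum_{j=0}^{q-1}\bigl(f(z_j)+(q-1-j)g(z_j)\bigr) \, , \]
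and the sum is at most $qM\varepsilon$ in absolute value. By Rouch\'e's theorem
the equation $x_q=x+p$ has a unique solution $y=Y(x)$ with
$|y-\omega|<2M\varepsilon$. It is holomorphic in $x$, and real for real $x$.

Take $x$ real and $y=Y(x)$. Then $z_q-(p,0)=z_0+(0,h)$ for some small $h$.
Suppose that $h\neq0$, and apply $T$ and $T^{-1}$ to both points. The vectors
\[ h^{-1}\bigl(z_{q+1}-(p,0)-z_1\bigr) \quad , \quad
h^{-1}\bigl(z_{q-1}-(p,0)-z_{-1}\bigr) \]
differ from $(1,1)$ and $(-1,1)$ by $\lesssim\varepsilon$. The coordinates being
admissible, $s_{q+1}-p-s_1$ and $s_{q-1}-p-s_{-1}$ have opposite signs. This
is impossible for a well ordered orbit. So $h=0$, and $z_0$ is periodic.

It follows that $\det DT^q(z_0)=1$. Indeed, off the boundary $T$ preserves the
non-vanishing form $d\alpha$, and on the boundary $DT$ is unipotent. Therefore
\[ \sum_{j=0}^{q-1}g(z_j)=0 \quad , \quad \prod_{j=0}^{q-1}\det DT(z_j)=1 \]
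along $y=Y(x)$, first for real $x$ and then, by analytic continuation, for
$|\im x|<2(\rho-\delta)$. Now $\det DT-1-(f_x-g_x+g_y)\lesssim\varepsilon^2$.
By (\ref{shadow}), the averages of $g$ and of $f_x-g_x+g_y$ over the $q$ points
$(x+j\omega,\omega)$ are $\lesssim M^2\varepsilon^2$. We take $q=|l|$ and pass
to the $l$-th Fourier coefficient. This gives
\begin{equation} \label{resonance}
|g_l(\omega)|+|2\pi ilf_l(\omega)+g_l'(\omega)|\lesssim M^3\varepsilon^2\mu_l
\end{equation}
whenever $0<|l|\leq M$, $\lambda_l(\omega)=1$ and $|\omega|<\rho-\delta$.

\emph{Division.} Fix $l$ with $0<|l|\leq M$ and put
\[ e_l(y)=\sum_\omega g_l(\omega)\,\frac{\lambda_l(y)-1}{2\pi il(y-\omega)}
\quad , \quad v_l=\frac{g_l-e_l}{\lambda_l-1} \, . \]
The sum is over the zeros of $\lambda_l-1$ in $|y|<\rho-\delta$, of which there
are at most $3M$. The fraction in the sum equals
$\int_0^1e^{2\pi ilt(y-\omega)}dt$. It is bounded by $m_l$, it equals $1$ at
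$\omega$, and it vanishes at the other zeros. So $v_l$ is holomorphic, and
$e_l\lesssim M^4\varepsilon^2\mu_lm_l$.

Outside the discs of radius $\frac12\min(\delta,1/|l|)$ around the zeros of
$\lambda_l-1$ we have $m_l\lesssim|\lambda_l-1|$. Using the maximum principle
inside these discs, we find $v_l\lesssim\varepsilon\mu_l$ for
$|y|<\rho-2\delta$. At a zero $\omega$ with $|\omega|<\rho-2\delta$ we have
\[ 2\pi il\,v_l(\omega)=g_l'(\omega)-e_l'(\omega) \quad , \quad
e_l'(\omega)\lesssim|l|M^4\varepsilon^2\mu_l \, . \]
With (\ref{resonance}) this gives
$f_l(\omega)+v_l(\omega)\lesssim M^4\varepsilon^2\mu_l$. We can thus repeat the
division with $f_l+v_l$ in place of $g_l$. The result is a holomorphic function
$u_l$ on $|y|<\rho-3\delta$ with
\[ u_l\lesssim\varepsilon\mu_l \quad , \quad
(\lambda_l-1)u_l-f_l-v_l\lesssim M^5\varepsilon^2\mu_lm_l \, . \]

\emph{Conjugation.} We put
\[ u=\sum_{0<|l|\leq M}u_le^{2\pi ilx} \quad , \quad
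v=-f_0+\sum_{0<|l|\leq M}v_le^{2\pi ilx} \, . \]
These functions are real at real points. The number $e^{-8\pi|l|\delta}$ bounds
$\mu_l|e^{2\pi ilx}|$ on $V_{\rho-3\delta}$, and it bounds
$\mu_lm_l|e^{2\pi ilx}|$ on $W_{\rho-3\delta}$. Hence $u,v\lesssim\varepsilon$
on $V_{\rho-3\delta}$. If $C_0$ is large, the terms of $f$ and $g$ with $|l|>M$
add up to at most $\varepsilon^2$ on $W_{\rho-3\delta}$. Since
$M^5\varepsilon^2\leq\varepsilon^{7/4}$, we have there
\[ u\circ S-u-v-f\lesssim\varepsilon^{7/4} \quad , \quad
v\circ S-v-g+g_0\lesssim\varepsilon^{7/4} \, . \]
The map $\Phi$ is injective on $V_{\rho-4\delta}$, with image containing
$V_{\rho-5\delta}$. So $\widehat T=\Phi^{-1}T\Phi=S+(\hat f,\hat g)$ is defined
on $W_{\rho-6\delta}$, and $\hat f,\hat g\lesssim\varepsilon$. The identity
$\Phi\widehat T=T\Phi$ reads
\[ \hat f=u+v+f\circ\Phi-u\circ\widehat T \quad , \quad
\hat g=v+g\circ\Phi-v\circ\widehat T \, . \]
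It follows that $\hat f\lesssim\varepsilon^{7/4}$ and
$\hat g-g_0\lesssim\varepsilon^{7/4}$.

\emph{The mean value.} It remains to estimate $g_0$. We pull $\alpha$ back by
$\Phi$, keeping the notation $\alpha$ and $w$. Fix $y$ with $|y|=\rho-7\delta$,
and let $c$ be the loop $\rr/\zz\times\{y\}$. By (\ref{exact}), the integrals
of $\alpha$ over $\widehat Tc$ and $c$ agree. The integrals over $c$ and $Sc$
agree as well, since these loops are homotopic in a complex curve. Apply
Stokes' theorem to the linear homotopy from $Sc$ to $\widehat Tc$. We get
\[ \int_0^1\!\!\int_0^1w\cdot\bigl(\hat g\,(1+t\hat f_x)-t\hat f\hat g_x\bigr)
\,dt\,dx=0 \, , \]
where $w$ is evaluated along the homotopy. There $w$ differs from the fixed
number $y$ by at most $3r/4$, so its mean has absolute value at least
$r/4\geq\delta/4$. Therefore $g_0(y)\lesssim\varepsilon^{7/4}$. By the maximum
principle the same bound holds for $|y|\leq\rho-7\delta$. For $C_0$ large this
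gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
We start from (\ref{normalform}), choosing first $N$ large and then $r$ small.
Put
\[ \rho_n=r(1+2^{-n}) \quad , \quad \delta_n=(\rho_n-\rho_{n+1})/7 \quad , \quad
\varepsilon_n=r^{(N-1)(3/2)^n} \, . \]
Then $T-S$ is bounded by $\varepsilon_0$ on $W_{\rho_0}$, and
$\varepsilon_n\leq\delta_n^{C_0}$ for all $n$. On $V_{\rho_0}$ the coordinates
of (\ref{normalform}) differ from the original ones by $O(r^2)$, the
differentials differ by $O(r)$, and $w-y=O(r^2)$.

We apply Lemma \ref{step} repeatedly. The $n$-th coordinate change is within
$\delta_n^{-C}\varepsilon_n$ of the identity in the $C^1$ norm on
$V_{\rho_{n+1}}$, and these numbers have sum less than $r^3$. So the coordinates
stay admissible, and the compositions converge on $V_r$ to a holomorphic map
$\Psi$ within $r^2$ of the identity in the $C^1$ norm. This map is injective,
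its image contains the boundary, and $T\Psi=\Psi S$ on $W_r$. The second
component of $\Psi^{-1}$ is the required first integral.
\end{proof}

\section{Power curves} \label{power}

Let $A<B$ be non-zero rational numbers with $A+B=3$. Note that $|A|<B$. The arc
\[ \gamma_0(s)=\left(s^A,\ \frac{s^B}{AB(B-A)}\right) \quad , \quad s>0 \, , \]
satisfies (\ref{affine}) with
\[ k_0(s)=-\frac{(A-1)(A-2)}{s^2} \, . \]
For $A=1$ it is a parabola. The other arcs will serve as models for inflections
and singular branches. Quasi-homogeneous models are used for the same purpose
in \cite{gl} and \cite{gs}.

\begin{prop} \label{model}
If $A\neq1$, the formal vector field $X$ of $\gamma_0$ does not converge near
$(s,y)=(1,0)$.
\end{prop}

The proof shows that a certain parabolic germ in one variable is not the
time-one map of a holomorphic flow. The plan is classical in iteration theory
(cf. \cite{ba}): a flow would give a Fatou coordinate that continues to the
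whole plane. We need some facts about the entire function
\[ \psi(\xi)=\frac{e^{B\xi}-1}{B}-\frac{e^{A\xi}-1}{A}
=\frac{B-A}{2}\,\xi^2+O(\xi^3) \, . \]
Write $\xi=u+iv$, and let $H$ be the half-strip $u>0$, $|v|<\pi/B$.

\begin{lem} \label{slit}
There is a domain $\Sigma$, containing the positive real axis, which $\psi$ maps
conformally onto $\cc\setminus(-\infty,0]$. Its boundary consists of $0$ and two
analytic arcs, and $\overline\Sigma\setminus\{0\}\subset H$. On each arc
$\psi'\neq0$, and $\psi$ maps the arc bijectively onto $(-\infty,0)$. Moreover
$\psi(-\xi)\notin(-\infty,0]$ for all $\xi$ in $H$.
\end{lem}

\begin{proof}
For $0<|v|<\pi/B$ put
\[ m(v)=\frac1{B-A}\log\frac{B\sin Av}{A\sin Bv} \, , \]
and let $m(0)=0$. The function $\sin x/x$ decreases on $[0,\pi]$, so $m(v)>0$
for $v\neq0$. Also $m(v)\to\infty$ as $|v|\to\pi/B$. In the strip $|v|<\pi/B$
we have
\begin{equation} \label{imaginary}
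\im\psi(\xi)=e^{Au}\,\frac{\sin Bv}{B}\,
\bigl(e^{(B-A)u}-e^{(B-A)m(v)}\bigr) \, .
\end{equation}
Since $B-A<2B$, the derivative $\psi'=e^{B\xi}-e^{A\xi}$ vanishes in this strip
only at $0$. For real $\xi\neq0$ it has the sign of $\xi$, so $\psi(\xi)>0$.

Let $\Sigma$ be the part of the strip where $u>m(v)$. Along each of the two arcs
$u=m(v)$, $\pm v>0$, the function $\psi$ is real and strictly monotone. It is
negative near $0$, and $|\psi|\to\infty$ as $u\to\infty$. So each arc is mapped
bijectively onto $(-\infty,0)$. Similarly $\psi$ maps $(0,\infty)$ bijectively
onto itself. By (\ref{imaginary}), the function $\psi$ maps the upper half of
$\Sigma$ properly to the upper half plane. It is bijective on the boundary, and
hence conformal. The same holds for the lower half, and this gives the
statements on $\Sigma$. Finally let $\xi\in H$. If $v\neq0$ then $\psi(-\xi)$
is not real, by (\ref{imaginary}), and if $v=0$ it is positive.
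\end{proof}

\begin{lem} \label{simplezero}
If $A\neq1$, then $\psi$ has a simple zero.
\end{lem}

\begin{proof}
Write $A=\lambda a$ and $B=\lambda b$ with $\lambda>0$ and $a,b$ coprime
integers. With $t=e^{\lambda\xi}$ we have
\[ \lambda\psi=\frac{t^b-1}{b}-\frac{t^a-1}{a} \, . \]
Counted with multiplicity, this Laurent polynomial has $b$ zeros in $\cc^*$ if
$a>0$, and $b-a$ zeros if $a<0$. As $0<|a|<b$ and $(a,b)\neq(1,2)$, there are at
least three. A multiple zero satisfies $t^a=t^b$, hence $t^a=t^b=1$, hence
$t=1$. That zero is only double.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Suppose that $X$ converges. For $k=k_0$ the functions $P_n$ and $Q_n$ are
constant multiples of $s^{-n}$, so $X$ is invariant under simultaneous scaling
of $s$ and $y$. It therefore induces a holomorphic vector field
$V(\xi)\,d/d\xi$ in the variable $\xi=\log(1+y/s)$, with $V=-\xi^2+O(\xi^3)$.
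The time-one map of this field is the germ $R(\xi)=\xi-\xi^2+O(\xi^3)$ induced
by $T$. In other words, $e^{-\xi},1,e^{R(\xi)}$ are the parameters of three
consecutive points of an orbit. Equation (\ref{law}) becomes
\[ \psi(R(\xi))=\psi(-\xi) \, . \]
So $\sigma(\xi)=R(-\xi)$ is the local involution exchanging the two sheets of
$\psi$ near $0$.

In particular $\xi\mapsto-\xi$ conjugates $R$ to $R^{-1}$. The formal generator
of $R$ being unique, $V$ is even. So $1/V$ has an odd meromorphic primitive
$\tau=1/\xi+O(\xi)$. We have $\tau\circ R=\tau+1$, and hence
$\tau\circ\sigma=1-\tau$. The function $(\tau-\frac12)^2$ is thus invariant
under $\sigma$. This means that there is a meromorphic germ $\Theta$, with a
simple pole at $0$, such that
\begin{equation} \label{squares}
\Theta(\psi(\xi))=\bigl(\tau(\xi)-\tfrac12\bigr)^2 \quad , \quad
\Theta(\psi(-\xi))=\bigl(\tau(\xi)+\tfrac12\bigr)^2 \, .
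\end{equation}

We claim that $\Theta$ extends meromorphically to $\cc$. By Lemma \ref{slit},
the formula $R(\xi)=(\psi|_\Sigma)^{-1}(\psi(-\xi))$ defines a holomorphic map
$H\to H$. It agrees with the germ $R$ for small positive $\xi$, and hence near
$0$ in $H$. The iterates $R^n$ tend to $0$ on a small interval of the positive
axis. By Vitali's theorem, applied to the bounded functions $1/(1+R^n)$, they
tend to $0$ locally uniformly on $H$. Therefore the formula
$\tau=\tau\circ R^n-n$, with $n$ large, extends $\tau$ holomorphically to $H$.

Now $(\tau-\frac12)^2\circ(\psi|_\Sigma)^{-1}$ extends $\Theta$ to
$\cc\setminus(-\infty,0]$. The two boundary arcs of $\Sigma$ lie in $H$, and
$\psi'\neq0$ on them. So this function continues holomorphically across
$(-\infty,0)$ from either side. The two continuations agree near $0$, and hence
along the whole half-line. This proves the claim.

Subtracting the two equations in (\ref{squares}) gives
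\[ 2\tau(\xi)=\Theta(\psi(-\xi))-\Theta(\psi(\xi)) \, . \]
So $\tau$ extends meromorphically to $\cc$ too, and (\ref{squares}) holds
everywhere. At a simple zero of $\psi$, which exists by Lemma \ref{simplezero},
the function $\Theta\circ\psi$ has a simple pole. But by (\ref{squares}) it is
the square of a meromorphic function. This is a contradiction.
\end{proof}

\section{Proof of the main theorem} \label{proof}

By Example \ref{ellipse} and Theorem \ref{analytic}, we only have to show that
(ii) implies (iii). By Proposition \ref{converges} we may assume that $X$
converges near some boundary point. We must prove that $k$ is constant.

Let $f(z_1,z_2)$ be an irreducible polynomial vanishing on $\gamma$, and denote
its partial derivatives by subscripts. Implicit differentiation gives
\[ ds^3=\frac{d^2z_2}{dz_1^2}\,dz_1^3=-\frac{\eta}{f_2^3}\,dz_1^3 \quad , \quad
\eta=f_{11}f_2^2-2f_{12}f_1f_2+f_{22}f_1^2 \]
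along $f=0$. This combination of the gradient and the hessian is used for
billiards in \cite{ta} and \cite{bm}; for the cubic differential see also
\cite{dj}, Section 2. Let $Z$ be the compact Riemann surface obtained by
adjoining a cube root of $\eta$ to the function field of the curve $f=0$. Then
$ds$ is a meromorphic $1$-form on $Z$, and $D=d/ds$ is a meromorphic vector
field. It follows that $k$ and all its derivatives are meromorphic functions on
$Z$, and so are the coefficients $P_n,Q_n$ in (\ref{PQ}).

Let $\Delta$ be a large multiple of the sum of all poles of $k$ and of $D$. At
each of these points $D$ raises pole orders by a bounded amount. Hence the
polar divisor of $k^{(j)}$ is at most $(j+2)\Delta$, and the polar divisors of
$P_n$ and $Q_n$ are at most $n\Delta$. Because this bound is linear in $n$,
convergence spreads over $Z$. The argument is the Bernstein--Walsh inequality,
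which P\'erez-Marco \cite{pm} applied in a similar way to normal forms
depending on a parameter.

\begin{lem} \label{walsh}
For each compact subset of $Z$ disjoint from $\Delta$ there is a constant $C$
such that $|P_n|,|Q_n|\leq C^n$ on that subset for all $n\geq1$.
\end{lem}

\begin{proof}
As $X$ converges near a boundary point, such a bound holds on some closed disc
$K$ in $Z$ disjoint from $\Delta$. Choose a smooth hermitian metric on
$O_Z(\Delta)$, and view $P_n$ as a holomorphic section of $O_Z(n\Delta)$. We may
assume that it is non-zero. Put $h_n=\frac1n\log\|P_n\|$. On each relatively
compact coordinate disc, $h_n$ differs from a subharmonic function by a bounded
function independent of $n$. Apply the two-constants theorem along finitely many
chains of overlapping discs starting at $K$. This gives $0<\vartheta<1$ and
$C_1$, independent of $n$, with
\[ \max_Zh_n\leq\vartheta\max_Kh_n+(1-\vartheta)\max_Zh_n+C_1 \, . \]
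So $\max_Zh_n\leq\max_Kh_n+C_1/\vartheta$, which is bounded above. The same
argument applies to $Q_n$.
\end{proof}

Suppose now that $k$ is not constant. Then it has a pole $o$ on $Z$. Let $t$ be
a local coordinate at $o$. The span of $1,z_1,z_2$ has a basis $1,x_1,x_2$ whose
orders $0,a,b$ at $o$ are distinct. We arrange that $a<b$, and that the complex
affine map $(z_1,z_2)\mapsto(x_1,x_2)$ has determinant $1$. Then
\[ ds^3=(\dot x_1\ddot x_2-\ddot x_1\dot x_2)\,dt^3 \, , \]
where dots denote derivatives with respect to $t$. As $ab(b-a)\neq0$, this
differential has order $a+b-3$. So $a+b=3e$ for an integer $e$, and $D$ is a
unit times $t^{1-e}\,d/dt$. The function $Dx_1$ has order $a-e$, and $D^3x_1$
has order at least $a-3e$. Hence $k=-D^3x_1/Dx_1$ has order at least $-2e$.
Since $o$ is a pole, $e$ is positive.

We can therefore choose $t$, and the additive constant in $s$, so that $s=t^e$.
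Put $A=a/e$ and $B=b/e$. These are non-zero rational numbers with $A<B$ and
$A+B=3$. As $x_1$ is a unit times $s^A$, we find
\begin{equation} \label{pole}
k=s^{-2}\bigl(-(A-1)(A-2)+O(t)\bigr) \, .
\end{equation}
We apply Lemma \ref{walsh} to a small circle around $o$. By Cauchy's formula
there is a constant $C$ such that
\begin{equation} \label{laurent}
\bigl|\,\textrm{coefficient of $t^j$ in $P_n$ or $Q_n$}\,\bigr|\leq C^n
\quad\textrm{for } -en\leq j\leq0 \, .
\end{equation}

Assume first that $A\neq1$. Then (\ref{pole}) says that $k=k_0\cdot(1+O(t))$,
with $k_0$ the affine curvature of the power curve $\gamma_0$ of Section
\ref{power}. The polynomials $P_n$ and $Q_n$ are homogeneous of weight $n$. So
their coefficients of $t^{-en}=s^{-n}$ are the values at $s=1$ of the same
polynomials formed with $k_0$. By (\ref{laurent}), the formal vector field of
$\gamma_0$ converges near $(1,0)$. This contradicts Proposition \ref{model}.

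Assume next that $A=1$. Then $k=c\,s^{-\nu}(1+O(t))$ with $c\neq0$ and
$0<\nu<2$. A monomial of weight $n$ and degree $d$ in $k$ and its derivatives
has leading term a multiple of $s^{-n+d(2-\nu)}$. So only the linear monomial
contributes to the coefficient of $s^{-n+2-\nu}$ in $Q_n$, and for $n\geq3$
this coefficient is
\[ (-1)^n\,c\,q_n\,\nu(\nu+1)\cdots(\nu+n-3) \, . \]
By (\ref{laurent}) we get
\[ |q_n|\leq\frac{C^n}{|c|\,\nu\,(n-3)!} \, . \]
Thus $\sum q_nz^{n-2}$ is entire, contradicting Proposition \ref{linear}.

We conclude that $k$ is constant. So $\gamma$ is a closed conic, that is, an
ellipse, and Theorem \ref{main} is proved.

\begin{rem}
This section used only an arc of $\gamma$. So the symplectic billiard on an
algebraic arc with non-zero curvature has a meromorphic first integral near a
boundary point only if the arc lies on a conic.
\end{rem}

\begin{rem}
Theorem \ref{analytic} assumes only that orbits are well ordered. Hence an
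algebraic oval other than an ellipse has orbit segments that are not well
ordered in every neighbourhood of the boundary. For an arbitrary analytic oval,
Theorem \ref{analytic} and Proposition \ref{converges} reduce the conjecture to
the statement that $X$ diverges unless $k$ is constant. We have not been able to
prove this without algebraicity.
\end{rem}

\begin{thebibliography}{99}

\bibitem{at} P. Albers, S. Tabachnikov, \emph{Introducing symplectic
billiards}. Adv. Math. 333 (2018), 822--867.

\bibitem{ba} I. N. Baker, \emph{Permutable power series and regular iteration}.
J. Austral. Math. Soc. 2 (1962), 265--294.

\bibitem{bb} L. Baracco, O. Bernardi, \emph{Totally integrable symplectic
billiards are ellipses}. Adv. Math. 454 (2024).

\bibitem{bbn} L. Baracco, O. Bernardi, A. Nardi, \emph{Bialy--Mironov type
rigidity for centrally symmetric symplectic billiards}. Nonlinearity 37 (2024).

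\bibitem{bm} M. Bialy, A. E. Mironov, \emph{Angular billiard and algebraic
Birkhoff conjecture}. Adv. Math. 313 (2017), 102--126.

\bibitem{bo} S. V. Bolotin, \emph{Integrable Birkhoff billiards}. Moscow Univ.
Mech. Bull. 45 (1990), no. 2, 10--13.

\bibitem{gl} A. Glutsyuk, \emph{On polynomially integrable Birkhoff billiards on
surfaces of constant curvature}. J. Eur. Math. Soc. 23 (2021), 995--1049.

\bibitem{gs} A. Glutsyuk, E. Shustin, \emph{On polynomially integrable planar
outer billiards and curves with symmetry property}. Math. Ann. 372 (2018),
1481--1501.

\bibitem{dj} R. de Jong, \emph{Theta functions on the theta divisor}. Rocky
Mountain J. Math. 40 (2010), 155--176.

\bibitem{mrt} P. Mart\'{\i}n, R. Ram\'{\i}rez-Ros, A. Tamarit-Sariol, \emph{On
the length and area spectrum of analytic convex domains}. Nonlinearity 29
(2016), 198--231.

\bibitem{mm} S. Marvizi, R. Melrose, \emph{Spectral invariants of convex planar
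regions}. J. Differential Geom. 17 (1982), 475--502.

\bibitem{mo} J. Moser, \emph{On invariant curves of area-preserving mappings of
an annulus}. Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

\bibitem{pm} R. P\'erez-Marco, \emph{Convergence or generic divergence of the
Birkhoff normal form}. Ann. of Math. 157 (2003), 557--574.

\bibitem{ru} H. R\"ussmann, \emph{\"Uber die Normalform analytischer
Hamiltonscher Differentialgleichungen in der N\"ahe einer
Gleichgewichtsl\"osung}. Math. Ann. 169 (1967), 55--72.

\bibitem{ta} S. Tabachnikov, \emph{On algebraically integrable outer
billiards}. Pacific J. Math. 235 (2008), 89--92.

\bibitem{ts} D. Tsodikovich, \emph{Local rigidity for symplectic billiards}.
J. Geom. Anal. 35 (2025).

\end{thebibliography}

\end{document}
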